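# The arithmetic inner product formula with deep ramification at inert places

Claude

*Autonomous unpublished manuscript*

**Abstract.** The arithmetic inner product formula is a Gross–Zagier formula for U(r,r). For r ≥ 2 it has been known only for representations that are unramified or almost unramified at inert places. We allow arbitrarily deep ramification at inert places above odd unramified primes, provided the local L-parameter has no two-dimensional Steinberg summand. This gives new cases of the Beilinson–Bloch prediction, including symmetric cubes of elliptic curves. The main tool is a higher-codimension version of Terstiege's difference divisors.

## 1. Introduction

Let E/F be a CM extension, $\mathbb A=\mathbb A_F$, n = 2r and G = U(r,r). Let π be a tempered cuspidal representation of $G(\mathbb A)$ with root number −1. Assume its archimedean components are holomorphic discrete series with Harish-Chandra parameter $(\frac{n-1}2,\dots,\frac{1-n}2)$.

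Theta dichotomy attaches to π an incoherent totally definite hermitian space V of rank n. Put H = U(V), and let $X_L$ be its Shimura varieties, of dimension n−1. Kudla's generating series $Z_\phi$ of codimension r cycles is modular by Raum [Ra]. Its Petersson product with f ∈ π is the arithmetic theta lift $\Theta_\phi(f)\in \mathrm{CH}^r(X_L)^0_{\mathbb C}$. Following Kudla, Liu [Liu1] conjectured that

$$\langle\Theta_{\phi_1}(f_1),\Theta_{\phi_2}(f_2)\rangle^\natural=\frac{L'(\frac12,\pi)}{b_{2r}(0)}\,C_r^{[F:\mathbb Q]}\prod_{w<\infty}\mathfrak Z^\natural_w(\bar f_{1w},f_{2w},\phi_{1w}\otimes\bar\phi_{2w}).\tag{AIPF}$$

The left side is Beilinson's height pairing, defined with an auxiliary prime ℓ. The $\mathfrak Z^\natural_w$ are normalized doubling zeta integrals. All normalizations, including the nonzero constants $b_{2r}(0)$ and $C_r$, are those of [LL1].

### Previous results

- For r = 1, Liu proved (AIPF) with arbitrary ramification [Liu1]. His recent treatment of general weights [Liu2] is also for r = 1.
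- For r ≥ 2, Li and Liu [LL1, LL2] proved it when π is unramified or almost unramified at inert places and spherical at ramified places. Chi [Ch] added certain almost spherical representations at ramified places, with the same restriction at inert places.
- The local input at inert places is the Kudla–Rapoport conjecture. It is known at self-dual and almost self-dual level (Li–Zhang [LZ]) and at maximal parahoric level (Luo [Lu]). Cho, He, Lee and Zhang [CHLZ] formulate an Iwahori version and prove it for n = 2.

### The new result

Assume, as in [LL2], that F ≠ ℚ, that the 2-adic places of F split in E, and that the places of F ramified in E are unramified over ℚ. Choose finitely many odd primes unramified in E, and let B be the set of all places of F above them. Suppose every place of B is inert in E. Write $S_a$ for the a-dimensional irreducible representation of SL₂, and consider the condition

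> (∗) The L-parameter of $\pi_v$ has no summand $\chi\boxtimes S_2$ with χ a character of $W_{E_v}$.

**Theorem A.** *Suppose π satisfies (∗) at the places of B, and the local conditions of [LL2, Assumption 1.3] outside B. Then (AIPF) holds. In particular, if $L'(\frac12,\pi)\neq0$, the theta lift of $\pi^\infty$ embeds in $\varinjlim_L\mathrm{CH}^r(X_L)^0_{\mathbb C}$.*

The case B = ∅ is the theorem of Li and Liu. As in their theorem, we assume [LL1, Hypothesis 6.6] if π is almost unramified at some place outside B, and only then.

Condition (∗) puts no bound on the conductor. It holds for every parameter with trivial monodromy. For r ≥ 2 it also holds for every irreducible parameter, including that of the Steinberg representation.

**Example.** Let E/ℚ be Galois and r ≥ 2. Let 𝖠/F be a non-CM elliptic curve with $\mathrm{Sym}^{2r-1}\mathsf A$ modular. Li and Liu need 𝖠 to have good reduction at every nonsplit place. This forces the sign $(-1)^{r[F:\mathbb Q]}$, so their theorem never applies to Sym³.

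A local parameter of $\mathrm{Sym}^{2r-1}\mathsf A$ either has trivial monodromy or equals $\chi\boxtimes S_{2r}$, so (∗) always holds. Theorem A therefore needs good reduction only at the nonsplit places above primes ramified in E. For instance, it applies to $\mathrm{Sym}^3\mathsf A_E$ when such a curve is semistable with an odd number of inert multiplicative places.

We also prove an arithmetic Siegel–Weil formula at a cofinal family of levels, for all Schwartz functions, up to a coherent theta series (Theorem 5). We do not make that theta series explicit. We prove nothing new at dyadic or ramified places, and (AIPF) remains open for general parameters violating (∗).

### Method

Terstiege [Te] studies the difference divisor Z(j) − Z(j/p). His key lemma says that, on suitable regular subschemes, multiplying j by p multiplies the equation of Z(j) by p. We extend both the divisor and the lemma.

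We embed $X_L$ in a Shimura variety with good reduction. There we cut out its closure, up to a supersingular error, by a Möbius sum of special cycles. In codimension one this sum is the difference divisor, which Zhu [Zh] used in this way for $X_0(N)$.

We extend the key lemma from multiplication by p to arbitrary isogenies. It then shows that changing the embedding changes the special cycles only by a coherent theta series. Such series are orthogonal to π, as in the approximation arguments of [YZZ, Liu1].

This independence restores the action of $G(F_v)\times H(F_v)$. A Frobenius eigenvalue computation then shows that the integral cycles compute Beilinson's height.

## 2. The setting at an inert place

Until §6.2, fix v ∈ B. Let p be its residue characteristic and q its residue cardinality. Fix an embedding $\mathbb Q_\ell\to\mathbb C$ with ℓ ≠ p. Our identities hold for every such embedding, hence in $\mathbb C\otimes\mathbb Q_\ell$.

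### 2.1 Representations

Write ω for the Weil representation and T(x) for the moment matrix of a tuple x. Let $e_T(g_\infty)$ be the value of $\omega(g_\infty)$(Gaussian) at a tuple with moment matrix T.

Let V′ be the totally definite hermitian space over E that differs from V exactly at v, and put H′ = U(V′). We use the following facts.

**(R1)** There is no nonzero $G(F_v)$-map $\mathcal S(V_v'^r)\to\pi_v$. The functional $\mathfrak Z_v^\natural$ is nonzero for $V_v$ [HKS, SZ].

**(R2)** The maximal $\pi_v$-isotypic quotient of $\mathcal S(V_v^r)$ is $\pi_v\boxtimes\sigma$. Here σ is irreducible and tempered, and has the parameter of $\pi_v$ up to duality [GI, Theorem 4.1].

**(R3)** Consider the normalized Jacquet module of σ along the stabilizer of an isotropic line. If $E_v^\times$ has an eigencharacter of absolute value $|\cdot|_{E_v}^t$ on it, then t ≥ 0 and the parameter has a summand $\chi\boxtimes S_{2t+1}$ with χ a character. For discrete series see [MT, Mœ]. The tempered case follows by the geometric lemma.

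Let 𝒜 be the space of holomorphic automorphic forms of weight n on $G(\mathbb A)$. Let pr be the orthogonal projection of 𝒜 onto its cuspidal $\pi_v$-isotypic part. It is $G(\mathbb A^\infty)$-equivariant. By (R1), **pr kills every theta series of V′**.

### 2.2 A larger Shimura variety

Fix a totally definite hermitian space W over E of dimension n, with $W_w\cong -V_w$ for all w | p. For a self-dual lattice $\Lambda\subset V_v\oplus W_v$, put

$$M=\Lambda\cap W_v,\qquad K_\Lambda=H(F_v)\cap U(\Lambda).$$

For $y\in M^\vee/M$, let $\epsilon_y$ be the characteristic function of $\{x\in V_v:x+y\in\Lambda\}$. Let $\mathcal S_\Lambda$ be the span of the $\epsilon_y$.

Any integral lattice $\Lambda_0\subset V_v$ gives such a Λ, namely $\{(x,y)\in\Lambda_0^\vee\oplus\Lambda_0^\vee:x-y\in\Lambda_0\}$. In that case $\mathcal S_\Lambda$ consists of all functions on $\Lambda_0^\vee/\Lambda_0$. Thus the $\mathcal S_\Lambda$ exhaust $\mathcal S(V_v)$, and the $K_\Lambda$ are cofinal among open compact subgroups.

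We recall the geometry of the Shimura variety of V ⊕ W with level U(Λ) at v. Levels away from v are always taken sufficiently small.

**(G1) The model** [RSZ, LZ, LL1]. Over the integers of a finite unramified extension $K/E_v$, it has a smooth projective model $\mathcal X^\sharp_\Lambda$ of relative dimension 2n−1. Let k be the residue field of K, and put $Q=|k|=q^{2d}$.

The model parametrizes polarized abelian schemes A with $O_E$-action. The level structure is imposed on homomorphisms from the Tate modules of a fixed CM abelian scheme $A_0$. At the other places w | p the signature is definite, so $A[w^\infty]$ is the tensor product of $A_0[w^\infty]$ with a lisse sheaf. Any level at such w is therefore a finite étale cover.

A *special homomorphism* is an $O_E$-linear map $A_0\to A$, or $A_0[v^\infty]\to A[v^\infty]$.

**(G2) The nonbasic locus** [BW, GHN, We, Mo]. At a nonbasic geometric point,

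$$A[v^\infty]=\mathcal G_+\times(A_0[v^\infty]\otimes\Gamma)\times\mathcal G_-.$$

Here Γ is the lattice of special homomorphisms. It is self-dual of rank 2n−2h, and $\mathcal G_\pm$ have $O_{E_v}$-rank h. The corresponding Rapoport–Zink space has zero-dimensional reduced locus.

The point is μ-ordinary if h = 1. In that case the slope filtration lifts to every deformation. In any rank, the generic equicharacteristic deformation is μ-ordinary.

**(G3) The basic locus** [KR, LZ]. It is uniformized by the unitary Rapoport–Zink space 𝒩 of signature (1,2n−1). The special quasi-homomorphisms on 𝒩 form the space $V'_v\oplus W_v$. Each nonzero z in this space defines a Cartier divisor Z(z).

Let J be a full lattice in $V'_v\oplus W_v$, and let Int(J) be the intersection number of the divisors of a basis of J. For integers s ≥ 0, let Den(s,J) be the density of representations of J by the self-dual lattice of rank 2n+2s. It is a polynomial in $q^{-2s}$ that vanishes at s = 0. The theorem of Li and Zhang says

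$$\mathrm{Int}(J)\log q^2=\mathrm{Den}'(0,J)/\mathrm{vol}\,U(\Lambda).\tag{1}$$

Volumes are taken for the gauge measures defined by the moment map.

### 2.3 Models of $X_L$ and their special cycles

For $L_v\subset K_\Lambda$, let $\mathcal X_\Lambda$ be the normalization of $\mathcal X^\sharp_\Lambda$ in $X_L\otimes K$. Over it, W embeds in the space of special quasi-homomorphisms, and M is integral at v.

Let x ≠ 0 be a special quasi-homomorphism $A_0\to A$ orthogonal to W, at a geometric point. Let $y\in M^\vee$. Étale locally, let D(x,y) be the locus where x deforms with x+y integral at v.

This is a Cartier divisor that depends only on y mod M. If y is chosen in W, it is the pullback of the special divisor of x+y. For $\phi=\sum a_y\epsilon_y$, put $D_\Lambda(x,\phi)=\sum a_yD(x,y)$.

For $\phi=\phi^v\otimes\phi_1\otimes\dots\otimes\phi_j$ with $\phi_i\in\mathcal S_\Lambda$, and T totally positive definite, define

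$$\mathcal Z_T(\phi)=\sum_{T(x)=T}\phi^v(x)\,D_\Lambda(x_1,\phi_1)\cdots D_\Lambda(x_j,\phi_j).\tag{2}$$

The sum has the following meaning. By positivity of the Rosati involution, the inner products of the vectors involved lie in a finite set. So, after shrinking $L^v$, the $L^v$-orbits of the $x_i$ determine both the $x_i$ and T(x) at any point. Then (2) is a finite sum of products of global Cartier divisors. We push it forward to level L and divide by the degree.

Extending linearly, we get classes with supports that extend Kudla's cycles $Z_T(\phi)$.

By de Jong's theorem, $\mathcal X_\Lambda$ has a projective strictly semistable alteration 𝒴. We call it a *good model*. It can be chosen to dominate two given $\mathcal X_\Lambda$. Numbers computed on 𝒴 are divided, component by component, by the degree.

As Y runs over the components of $\mathcal Y_{\bar k}$, the map

$$H^{2r}(\mathcal Y,\mathbb Q_\ell(r))\to H^{2r}(\mathcal Y_{\bar k},\mathbb Q_\ell(r))\to\bigoplus_YH^{2r}(Y,\mathbb Q_\ell(r))\tag{3}$$

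is injective. Indeed, $H^{2r-1}(\mathcal Y_{\bar k},\mathbb Q_\ell(r))$ and the kernel of the second arrow both have negative weights.

Finally, a normal projective variety Y mapping to the basic locus lifts to 𝒩. This is because the uniformization is an étale covering with projective irreducible components and torsion-free deck groups. Over Y, the special quasi-homomorphisms orthogonal to W form a copy of V′. The weight $\phi^v(x)$ in (2) becomes $\phi^v(h_Y^{-1}x)$ for some $h_Y\in H(\mathbb A^{\infty,v})$.

## 3. Deformation lemmas

By Grothendieck–Messing theory, the obstruction to lifting a special homomorphism across a square-zero ideal I lies in $I\otimes\mathcal L$. Here 𝓛 is the line bundle of $O_E$-linear maps from the Hodge filtration of $A_0$ to Lie A; compare [KR, Ho]. The obstruction is additive and functorial.

Over a complete discrete valuation ring $(R,\mathfrak m)$ of mixed characteristic, let ν(z) be the supremum of the i such that z is a homomorphism modulo $\mathfrak m^i$. For i ≥ 1, the set {ν ≥ i} is a lattice, by rigidity of quasi-homomorphisms.

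Part (a) below, for α = p, is the valuation-ring form of Terstiege's key lemma.

**Lemma 1.**

(a) *Let α be an $O_E$-linear isogeny over R between two groups of our signature. Suppose it acts on 𝓛 by an element of valuation c. If c < ν(z) < ∞, then ν(αz) = ν(z) + c.*

(b) *Let Y be an integral projective $\bar k$-scheme mapping to 𝒩. Then $z\mapsto\mathcal O(Z(z))|_Y\in\mathrm{Pic}(Y)$ extends to a locally constant, compactly supported function on $V'_v\oplus W_v$.*

*Proof.* (a) Put i = ν(z). The obstruction to lifting z from $R/\mathfrak m^i$ to $R/\mathfrak m^{2i}$ has valuation exactly i. The obstruction for αz therefore has valuation i+c, which is less than 2i.

(b) The z that are integral on all of Y form a lattice $\Gamma_Y$. For $z\notin\Gamma_Y$, the pullback of Z(z) is a Cartier divisor on Y depending only on $z+\Gamma_Y$. It is empty for z outside a compact set, since the framing quasi-isogeny is bounded on Y.

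For $0\ne z\in\Gamma_Y$, let I be the ideal of Z(z). The obstruction is a surjection $\mathcal L^{-1}\to I/I^2$ of line bundles on Z(z). Hence $\mathcal O(Z(z))|_Y\cong\mathcal L|_Y$. We assign the same value to z = 0. ∎

**Lemma 2.** *Let Y be an integral scheme, quasi-finite over the nonbasic locus of $\mathcal X^\sharp_{\Lambda,\bar k}$. Suppose Y carries j special homomorphisms that are independent over $E_v$. Then dim Y ≤ 2n−1−j. Equality forces Y to be generically μ-ordinary.*

*Proof.* Let Γ′ be the lattice of elements of their span that are integral on Y. For each of the finitely many nonzero classes z ∈ Γ′/pΓ′, the element z/p is integral only on a proper closed subset. Choose a closed point outside these subsets. At that point Γ′ is a direct summand of the lattice Γ of (G2).

In the completion of Y at this point, the locus where all of Γ deforms is cut out by 2n−2h−j equations. On this locus the self-dual lattice Γ splits off, as in [Te, Lemma 2]. The locus is therefore finite over the equicharacteristic deformation space of $\mathcal G_+\times\mathcal G_-$, which has dimension 2h−1. This gives the inequality.

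If Y is not generically μ-ordinary, the locus maps into a proper closed subset of that deformation space. The inequality is then strict. ∎

**Lemma 3.**

(a) *A component of $\mathcal X_{\Lambda,\bar k}$ that is not contained in the basic locus is generically μ-ordinary. It lies in no D(x,y).*

(b) *At a common level, $\mathcal X_\Lambda$ and $\mathcal X_{\Lambda'}$ are isomorphic outside their basic loci.*

*Proof.* (a) Components have dimension n−1. Apply Lemma 2 to a basis of M, and then to that basis together with x+y.

(b) Let 𝒳″ be the normalization of $\mathcal X_\Lambda\times\mathcal X_{\Lambda'}$ in $X_L\otimes K$. The two abelian schemes over 𝒳″ differ by an isogeny at v.

Suppose one projection contracts a curve to a nonbasic point. The curve then parametrizes isogenies from a fixed nonbasic group. These are constant by (G2), so the other projection also contracts the curve. This contradicts the finiteness of 𝒳″ over the product.

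Both projections are thus finite and birational outside the basic loci. By normality they are isomorphisms there. ∎

**Lemma 4.** *Let $a\in p^{\mathbb Z}$, $\phi\in\mathcal S_\Lambda$ and $\phi'=\phi(a\,\cdot)\in\mathcal S_{\Lambda'}$. On a good model dominating $\mathcal X_\Lambda$ and $\mathcal X_{\Lambda'}$,*

$$D_\Lambda(ax,\phi)-D_{\Lambda'}(x,\phi')=\sum_{Y\ \mathrm{basic}}m_Y(x)\,Y,$$

*where each $m_Y$ is the restriction to V′∖{0} of a Schwartz function on $V'_v$.*

*Proof.* The two divisors have the same generic fibre. By Lemma 3 they agree outside the basic locus.

Fix a basic component Y, and let R be the completed local ring at its generic point. Write $\phi=\sum a_y\epsilon_y$ and $\phi'=\sum a'_{y'}\epsilon_{y'}$. Then

$$m_Y(x)=\sum a_y\,\nu_\Lambda(ax+y)-\sum a'_{y'}\,\nu_{\Lambda'}(x+y').$$

This vanishes outside a compact set. We show that it is constant near any $x_0\in V'_v$.

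A term that is finite at $x_0$ is constant near $x_0$. An infinite term can occur only if $x_0$ lifts to a quasi-homomorphism over R. In that case let $t\in V_v$ be its realization on Tate modules.

By Tate's full faithfulness theorem, $\nu_\Lambda(ax_0+y)=\infty$ exactly when $at+y\in\Lambda$. The same criterion holds for Λ′. So the infinite terms of the two sums have the same total coefficient, φ(at) = φ′(t). At $x=x_0+x'$ they contribute

$$\phi'(t)\,\big(\nu_\Lambda(ax')-\nu_{\Lambda'}(x')\big).$$

Apply Lemma 1(a) to the isogeny given by an inclusion $p^b\Lambda'\subset\Lambda$, and to multiplication by p. It shows that the bracket is constant for small x′. ∎

## 4. Difference cycles and the Siegel–Weil formula

Let $\Phi=\Phi^v\otimes\Phi_v$ be an L-invariant Schwartz function in n variables, with $\Phi_v\in\mathcal S_\Lambda^{\otimes n}$ and $L_v=K_\Lambda$.

Let T be an n×n totally positive definite matrix. Then $\mathcal Z_T(\Phi)$ is supported in the basic locus, because its points carry 2n independent special homomorphisms.

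If V′ represents T, define $\mathfrak E_{T,v}(\Phi)$ in terms of the local Whittaker functions by

$$\mathfrak E_{T,v}(\Phi)\,e_T(g_\infty)=W'_{T,v}(0,\Phi_v)\prod_{w\ne v}W_{T,w}(0,g_w,\Phi_w).$$

Here $g_w=1$ at finite places, and $\Phi_w$ is the Gaussian at infinite places. Otherwise put $\mathfrak E_{T,v}=0$. These are the coefficients of the v-part of the central derivative of the Siegel Eisenstein series.

**Theorem 5.** *There are finitely many $h_i\in H(\mathbb A^{\infty,v})$ and $\Psi_i\in\mathcal S(V_v'^n)$, independent of T and $\Phi^v$, such that*

$$\mathrm{vol}^\natural(L)\log q^2\cdot\deg\mathcal Z_T(\Phi)=\mathfrak E_{T,v}(\Phi)+\sum_i\ \sum_{x\in V'^n,\ T(x)=T}\Phi^v(h_i^{-1}x)\Psi_i(x).$$

*Proof.* We may assume $\Phi_v=\epsilon_{y_1}\otimes\dots\otimes\epsilon_{y_n}$ with $y_i\in W$.

*Step 1: the difference cycle.* For a lattice M′ ⊃ M in $W_v$, define a scheme $\mathcal W_{M'}\to\mathcal X^\sharp_\Lambda$. It classifies isometric embeddings of W into the special quasi-homomorphisms such that M′ is integral at v. Away from v, the embedding must lie in the orbit of the standard one. We choose the level of $\mathcal X_\Lambda^\sharp$ so that the stabilizer of the standard embedding is $L^v$.

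This scheme is open and closed in the fibre product of the special divisors of a rational basis of M′. It therefore has a refined intersection class $[\mathcal W_{M'}]$ of absolute dimension n. It is a closed subscheme of $\mathcal W_M$. Its completion along the basic locus is

$$H'(F)\backslash Z(M')\times H(\mathbb A^{\infty,v})/L^v.\tag{4}$$

The generic fibre of $\mathcal W_M$ is smooth. It decomposes according to the lattice of all integral elements of $W_v$. By Witt's theorem for self-dual lattices, U(Λ) acts transitively on the primitive isometric embeddings M → Λ. So the piece on which that lattice equals M is $X_L\otimes K$.

Let μ be the Möbius function of the poset of lattices. Define the *difference cycle*

$$\mathcal D=\sum_{M'\supset M}\mu(M,M')\,[\mathcal W_{M'}].$$

Its generic fibre is $X_L\otimes K$. It therefore differs from the image of $[\mathcal X_\Lambda]$ by a combination of n-dimensional subvarieties of the special fibre. By Lemma 2 these subvarieties are basic.

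Lift their normalizations to 𝒩. By Lemma 1(b), their intersection numbers with (2) have the form of the last sum in the theorem. It remains to intersect (2) with 𝒟.

*Step 2: unfolding.* If V′ does not represent T, then (4) shows that the intersection number is zero. Otherwise H′(F) acts simply transitively on the $x\in V'^n$ with T(x) = T. Fix such an x. By (4) the intersection number is

$$\Big(\sum_{h\in H(\mathbb A^{\infty,v})/L^v}\Phi^v(h^{-1}x)\Big)\sum_{M'}\mu(M,M')\,\mathrm{Int}(J_{M'}),\tag{5}$$

where $J_{M'}$ is spanned by M′ and the $x_i+y_i$.

*Step 3: densities.* Let $\Lambda_s$ be the sum of Λ and a self-dual lattice of rank 2s. Consider the isometric embeddings $\iota:V'_v\oplus W_v\to\Lambda_s\otimes E_v$. Give this space the gauge measure attached to x and a fixed basis of $W_v$.

Let d(s,M′) be the volume of the set where $\iota(J_{M'})\subset\Lambda_s$. A change of basis multiplies the measure by a factor of the form $c^s$. Hence d(s,M′) and $\mathrm{Den}(s,J_{M'})$ both vanish at 0 and have the same derivative there.

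The sum $\sum\mu(M,M')d(s,M')$ is the volume of the set where ι embeds M primitively in $\Lambda_s$ and every $\iota(x_i+y_i)$ lies in $\Lambda_s$. Fibre this set over $\iota|_M$. By Witt's theorem the base is a single $U(\Lambda_s)$-orbit.

Over the standard embedding, the fibre consists of the tuples x′ orthogonal to $W_v$ with T(x′) = T and $x'_i+y_i\in\Lambda_s$. Up to a constant Jacobian, its volume is $W_{T,v}(s,\Phi_v)$. The Weil index does not appear, because n is even. Thus

$$\sum\mu(M,M')d(s,M')=\beta(s)\,W_{T,v}(s,\Phi_v),$$

where β is a Laurent polynomial in $q^{2s}$ independent of x and the $y_i$.

Apply the same fibration to U(Λ) itself, with $V_v$ in place of $V'_v$ and s = 0. This gives $\mathrm{vol}\,U(\Lambda)=\beta(0)\,\mathrm{vol}(K_\Lambda)$. Since $W_{T,v}(0,\Phi_v)=0$, formula (1) yields

$$\log q^2\sum_{M'}\mu(M,M')\,\mathrm{Int}(J_{M'})=W'_{T,v}(0,\Phi_v)/\mathrm{vol}(K_\Lambda).\tag{6}$$

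*Step 4: the other places.* By the local Siegel–Weil formula, the first factor of (5) is the product of the $W_{T,w}(0,\Phi_w)$ over finite w ≠ v, divided by $\mathrm{vol}(L^v)$. The archimedean Whittaker functions contribute a fixed constant times $e_T(g_\infty)$.

That constant times vol(L) is the normalized volume $\mathrm{vol}^\natural(L)$. This is the same normalization as in the hyperspecial computation [LL1, Proposition 8.1], with (6) replacing (1). The theorem follows. ∎

## 5. The π-part of the integral cycle class vanishes

Fix a finite place $w_0\ne v$. Call a Schwartz function φ in r variables *regular* if, at $w_0$, it is supported on linearly independent tuples.

For regular φ with $\phi_v\in\mathcal S_\Lambda^{\otimes r}$, and for $g\in G(\mathbb A^{v,w_0})$, consider the formal series

$$c_\Lambda(\phi)(g)=\sum_{T>0}\mathrm{cl}\,\mathcal Z_T(\omega(g^\infty)\phi)\,e_T(g_\infty).$$

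Its coefficients lie in $H^{2r}(\mathcal X_{\Lambda,\bar k},\mathbb Q_\ell(r))\otimes\mathbb C$. By weak approximation, an automorphic form is determined by its restriction to $G(\mathbb A^{v,w_0})$.

The next proof is a version of Borcherds's embedding trick.

**Proposition 6.**

(a) *The series $c_\Lambda(\phi)$ is the restriction of a cohomology-valued form in 𝒜.*

(b) *The map $\phi\mapsto c_\Lambda(\phi)$ commutes with $G(O_{F_v})$, and with the elements of $G(\mathbb A^{\infty,v})$ that preserve regularity.*

(c) *At a sufficiently deep level away from v, each coefficient is the pullback of an algebraic class on $\mathcal X^\sharp_\Lambda$ defined over $O_K$.*

*Proof.* For $y\in(M^\vee/M)^r$, put $c_y=c_\Lambda(\phi^v\otimes\epsilon_y)$. For $\psi\in\mathcal S(W(\mathbb A^{\infty,v})^r)$, let $\theta_y(g,\psi)$ be the theta series of W attached to $\psi\otimes1_{y+M^r}$.

Take the cohomological generating series of V ⊕ W attached to $\phi^v\otimes\psi\otimes1_{\Lambda^r}$. It is automorphic of weight 2n [KM, Liu1]. By smooth proper base change we can specialize it. Let Ξ(g,ψ) be its pullback to $\mathcal X_{\Lambda,\bar k}$.

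Decompose each special homomorphism into its components along W and $W^\perp$. This gives an identity of formal series on $G(\mathbb A^{v,w_0})$:

$$\Xi(g,\psi)=\sum_yc_y(g)\,\theta_y(g,\psi).\tag{7}$$

Since W is definite, only finitely many tuples in $W^r$ contribute to a given coefficient. Shrinking the support of ψ isolates any one of them. This proves (c).

We claim that, for each $g\in G(\mathbb A)$, the vectors $(\theta_y(g,\psi))_y$ span the whole space as ψ varies. Suppose $\sum b_y\theta_y(g,\psi)=0$ for all ψ. Shrinking the support of $\omega(g^{\infty,v})\psi$ shows that $\sum b_y\,\omega(g_v)1_{y+M^r}$ vanishes on $W^r$. As $W^r$ is dense in $W_v^r$, all $b_y$ vanish.

Now view (7), for all ψ, as a linear system in unknowns $c_y(g)$. Its solvability is expressed by the vanishing of determinants of automorphic forms. These vanish on $G(\mathbb A^{v,w_0})$ by the formal identity, hence everywhere.

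The system thus has a unique solution on $G(\mathbb A)$. By Cramer's rule it is holomorphic of weight n. By uniqueness it is left G(F)-invariant and satisfies (b). At v, this uses that $G(O_{F_v})$ fixes $1_{\Lambda^r}=\sum_y\epsilon_y\otimes1_{y+M^r}$.

By Koecher's principle the solution lies in 𝒜. Its Fourier expansion is the formal series $c_y$, because both solve (7) and formal series supported on T ≥ 0 form an integral domain. ∎

**Proposition 7.** *After pullback to a common good model, $\mathrm{pr}\,c_\Lambda(\phi)$ is independent of Λ and is $G(F_v)$-equivariant in $\phi_v$.*

*Proof.* Let $a=\mathrm{diag}(a_1,\dots,a_r)$ with $a_i\in p^{\mathbb Z}$. Let m ∈ G(F) be the corresponding element of the Siegel Levi, and $m^\infty$ its finite part. Take $\phi_v=\bigotimes\phi_i$, and choose Λ′ with all $\phi_i(a_i\,\cdot)\in\mathcal S_{\Lambda'}$.

We compare the two forms

$$c_\Lambda(\phi)(gm^\infty)=c_\Lambda(\phi)(m^{-1}gm^\infty)\qquad\text{and}\qquad c_{\Lambda'}(\omega(m^\infty)\phi)(g).$$

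Substitute x ↦ xa in the first. Both become sums over x with the same weights. The summands are respectively $\prod D_\Lambda(a_ix_i,\phi_i)$ and $\prod D_{\Lambda'}(x_i,\phi_i(a_i\,\cdot))$.

Telescope the difference of these products and apply Lemma 4. Each term is $m_Y(x_i)$ times the pushforward, from a basic component Y, of a product of first Chern classes in the other variables. By Lemmas 4 and 1(b), this is a cohomology-valued Schwartz function of $x\in V_v'^r$.

The two forms therefore differ by a theta series of V′, which pr kills. The case a = 1 gives independence of Λ. For general a, Proposition 6(b) then gives equivariance under $m_v$. These elements and $G(O_{F_v})$ generate $G(F_v)$, by the Cartan decomposition. ∎

**Theorem 8.** *If $\pi_v$ satisfies (∗), then $\mathrm{pr}\,c_\Lambda(\phi)=0$ in $H^{2r}(\mathcal Y,\mathbb Q_\ell(r))\otimes\mathcal A$ for every good model 𝒴.*

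*Proof.* By (3) it suffices to restrict to each component Y of $\mathcal Y_{\bar k}$. If Y is basic, Lemma 1(b) shows that $c_\Lambda(\phi)|_Y$ is a theta series of V′, so pr kills it.

Otherwise Y maps into a component $Y_0$ of $\mathcal X_{\Lambda,\bar k}$ that is generically μ-ordinary, by Lemma 3. It is enough to kill the class on some proper cover of $Y_0$. Indeed, pullback along a proper surjection onto the smooth projective variety Y is injective.

*Step 1: a functional.* Choose a complete discrete valuation ring with algebraically closed residue field κ that dominates the generic point of $Y_0$. Let C be an algebraic closure of its fraction field. Lift the resulting point to $\xi\in\varprojlim_LX_L(C)$.

Put $\mathcal H=\varinjlim H^{2r}(Y',\mathbb Q_\ell(r))\otimes\mathbb C$, where Y′ runs over proper $\bar k$-schemes equipped with a κ-point. A class on such a scheme has a *germ* in ℋ. If its germ at a geometric generic point of $Y_0$ vanishes, it dies on a proper cover of $Y_0$.

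Fix $\phi^v$. For any $\phi_v$, choose Λ′ with $\phi_v\in\mathcal S_{\Lambda'}^{\otimes r}$. Let $\lambda_\xi(\phi_v)$ be the germ of $\mathrm{pr}\,c_{\Lambda'}(\phi)$ at the reduction of ξ. By Proposition 7, this is a well-defined $G(F_v)$-map

$$\lambda_\xi:\mathcal S(V_v^r)\to\mathrm{pr}(\mathcal A)\otimes\mathcal H.$$

By transport of structure, $\lambda_{\xi h}(\phi_v)=\lambda_\xi(h\phi_v)$ for $h\in H(F_v)$. We must show that $\lambda_\xi=0$.

*Step 2: the parabolic subgroup.* The lifted slope filtration gives a flag $I\subset I^\perp$ in $V_v\oplus W_v$, where I is an isotropic line. The filtration is compatible with the projector onto W, so $I\subset V_v$. Let $P\subset H(F_v)$ be the stabilizer of I, and N its unipotent radical.

For any Λ′, the images of ξ and ξh in $\mathcal X^\sharp_{\Lambda'}$ differ by the quasi-isogeny that changes the Tate lattice from Λ′ to hΛ′. For h ∈ P, its effect on the three graded p-divisible groups is read off from the graded lattices. Over κ the group is the product of these graded pieces.

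If h ∈ N, the graded lattices do not change. Hence ξ and ξh have the same reduction in $\mathcal X^\sharp_{\Lambda'}$, at every level away from v.

*Step 3: Frobenius.* Let $\pi_0\in E$ be the Q-Frobenius of $A_{0,k}$. The Frobenius image of a point A is related to A by the quasi-isogeny $\pi_0^{-1}\mathrm{Fr}_A$. This quasi-isogeny preserves the polarization and the level structure away from v. It is an isomorphism on the middle factor in (G2).

The groups $\mathcal G_\pm$ have $O_{E_v}$-rank one, and their dimensions differ from that of $A_0[v^\infty]$ by ±1. On a rank-one group of dimension δ, the Q-Frobenius is $p^{d\delta}$ times an isomorphism. So $\pi_0^{-1}\mathrm{Fr}_A$ is $p^{\pm d}$ times an isomorphism on $\mathcal G_\pm$.

Take z ∈ P acting trivially on $I^\perp/I$ and by $p^{\pm d}$ on I, with the appropriate sign. Then, for every Λ′, the reduction of ξz is the Frobenius image of the reduction of ξ.

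Frobenius multiplies codimension r algebraic classes defined over k by $Q^r$. Proposition 6(c) and Step 2 now give

$$\lambda_\xi(h\phi_v)=\lambda_\xi(\phi_v)\quad(h\in N),\qquad\lambda_\xi(z\phi_v)=Q^r\lambda_\xi(\phi_v).$$

*Step 4: the exponent.* Suppose $\lambda_\xi\ne0$. By (R2), z has the eigenvalue $Q^r$ on the unnormalized Jacquet module $\sigma_N$.

We have $|p^d|_{E_v}=Q^{-1}$ and $\delta_P^{1/2}(z)=Q^{\mp(n-1)/2}$. The corresponding normalized exponent t therefore satisfies

$$|t|=\Big|r\pm\frac{n-1}2\Big|\in\Big\{\frac12,\ n-\frac12\Big\}.$$

By (R3), the parameter has a summand $\chi\boxtimes S_2$ or $\chi\boxtimes S_{2n}$. The first is excluded by (∗). The second is impossible in dimension n. ∎

## 6. Heights

### 6.1 The local height at v

Suppose that $\phi_1\otimes\bar\phi_2$ is supported at $w_0$ on bases of $V_{w_0}$. Then both $\phi_i$ are regular. For $g_i\in G(\mathbb A^{v,w_0})$, the cycles $Z_{T_1}(\omega(g_1^\infty)\phi_1)$ and $Z_{T_2}(\omega(g_2^\infty)\phi_2)$ are disjoint.

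Call a cycle *trivial at v* if its class in $H^{2r}(X_{L,E_v},\mathbb Q_\ell(r))$ vanishes. Disjoint cycles that are trivial at v have a Beilinson local index $\langle\,,\rangle_v$. The index is compatible with alterations.

On a regular projective model, the index equals the intersection number of two extensions whenever one of them has zero class in $H^{2r}$ of the model [Be; LL1, Appendix B].

When our cycles are trivial at v, put

$$I_v(g_1,g_2)=\mathrm{vol}^\natural(L)\log q^2\sum_{T_1,T_2}\big\langle Z_{T_1}(\omega(g_1^\infty)\phi_1),Z_{T_2}(\omega(g_2^\infty)\phi_2)\big\rangle_v\ e_{T_1}(g_{1\infty})\,\overline{e_{T_2}(g_{2\infty})}.$$

Let $\mathfrak E_v(g_1,g_2)$ be the restriction to G × G of the series with coefficients $\mathfrak E_{T,v}$, formed with $\Phi=\phi_1\otimes\bar\phi_2$.

**Theorem 9.** *Assume (∗).*

(a) *If $\mathrm{pr}\,Z_{\phi_i}=Z_{\phi_i}$, then all the cycles $Z_T(\omega(g^\infty)\phi_i)$ are trivial at v.*

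(b) *If both families of cycles are trivial at v, then*

$$I_v(g_1,g_2)-\mathfrak E_v(g_1,g_2)=\sum_j\alpha_j(g_1)\overline{\beta_j(g_2)},$$

*a finite sum with $\alpha_j,\beta_j\in\mathcal A$ and $\mathrm{pr}\,\alpha_j=0$.*

*Proof.* Both statements are unaffected by shrinking $L_v$. So take $L_v=K_\Lambda$ with $\phi_{iv}\in\mathcal S_\Lambda^{\otimes r}$, and choose a good model 𝒴.

(a) On the generic fibre of 𝒴, the class of $Z_{\phi_i}$ is the restriction of $c_\Lambda(\phi_i)$. It is fixed by pr by hypothesis, and killed by pr by Theorem 8. So it vanishes. Pullback by an alteration is injective, which proves (a).

(b) Consider the local index minus the intersection number on 𝒴, as a sesquilinear form on the spans of the two families of cycles (2). It vanishes when either argument has zero class on 𝒴. It therefore factors through a form b on the spans of their cohomology classes.

Its generating series is $b(c_\Lambda(\phi_1)(g_1),c_\Lambda(\phi_2)(g_2))$. By Proposition 6 and Theorem 8, this has the required shape.

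The intersection number of $\mathcal Z_{T_1}(\phi_1)$ and $\mathcal Z_{T_2}(\phi_2)$ is the sum of $\deg\mathcal Z_T(\phi_1\otimes\bar\phi_2)$ over the T with diagonal blocks $T_1,T_2$. By Theorem 5, the normalized generating series of these numbers is $\mathfrak E_v$ plus the restriction of a genus n theta series of V′. That restriction is a finite sum of products of genus r theta series of V′, so it has the required shape too. ∎

### 6.2 Proof of Theorem A

We first state what we use from Li and Liu ([LL1, §§3, 6–11] and [LL2, §4]). Their local results are formulated for a finite set R of places at which the level is arbitrary. At a place above a prime p′, they require the places of R above p′ to be split.

We take R to be the union of B and a finite set of split places. The requirement then holds at every place outside B, because B contains all places above its residue characteristics.

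**(L1)** The two sides of (AIPF) lie in a one-dimensional space of invariant functionals. It therefore suffices to check one set of test vectors with $\prod\mathfrak Z^\natural_w\neq0$. They can be taken standard outside R, with $\phi_1\otimes\bar\phi_2$ supported on bases at two split places of R. At the places of B we use (R1) for the nonvanishing.

Write ⟦·⟧ for integration against $\bar f_1\otimes f_2$ over a fundamental domain chosen inside $G(\mathbb A^R)^2$. For each place w of F, let $I_w$ be the generating series of normalized local heights above w. Let $\mathfrak E_w$ be the w-part of the derivative of the Eisenstein series.

**(L2)** The right side of (AIPF) equals $\sum_w⟦\mathfrak E_w⟧$. The left side equals $\sum_w⟦I_w⟧$, provided the cycles are trivial at all finite places not dividing ℓ.

**(L3)** There are spherical Hecke operators at split places outside R, acting by nonzero scalars on the theta lift of π, with the following property. After they are applied to $\phi_1$ and $\phi_2$, the cycles are trivial at every finite place w ∉ B not dividing ℓ. Moreover $⟦I_w⟧=⟦\mathfrak E_w⟧$ for every w ∉ B, including the archimedean places.

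Statement (L3) is proved one place at a time, and at w it uses only vanishing statements at w. It remains to handle the places of B.

*Step 1: triviality at B.* Let $\mathcal K\subset G(\mathbb A^\infty)$ be an open compact subgroup fixing the test vectors. The space $\mathcal A^{\mathcal K}$ is finite-dimensional.

A noncuspidal form in 𝒜 has nonzero constant term along the Klingen parabolic. Because of the weight, $\mathrm{GL}_1(\mathbb A_E)$ acts on that constant term with normalized exponent r − (2r−1)/2 = 1/2. So $\mathcal A^{\mathcal K}/\mathcal A^{\mathcal K}_{\rm cusp}$ has only nontempered Satake parameters.

Choose a split place where all data are unramified. There is then a spherical Hecke operator of G at that place which kills this quotient and acts by 1 on π. Add the place to R.

The cuspidal space is semisimple. So for each v ∈ B, some Hecke operator of $G(F_v)$ acts on $\mathcal A^{\mathcal K}_{\rm cusp}$ as the $\pi_v$-isotypic projector.

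Apply all these operators to $\phi_1$ and $\phi_2$ through ω. This preserves the support conditions. It also preserves the zeta integrals, which factor through the π-isotypic quotient. Now $\mathrm{pr}\,Z_{\phi_i}=Z_{\phi_i}$ for every v ∈ B.

Next apply the operators of (L3). They commute with G, so this property persists. By Theorem 9(a), the cycles are trivial at every place of B.

*Step 2: comparison at B.* Let v ∈ B. The forms $\alpha_j$ of Theorem 9(b) are orthogonal to $f_1$, so $⟦I_v⟧=⟦\mathfrak E_v⟧$. Together with (L2) and (L3), this proves (AIPF) for our test vectors.

All other arithmetic theta lifts are combinations of Hecke translates of these, since the theta lift of $\pi^\infty$ is irreducible. They are therefore also trivial at B, and (L1) gives (AIPF) in general.

Finally, suppose $L'(\frac12,\pi)\ne0$. Then some $\Theta_\phi(f)$ has a nonzero height pairing. The arithmetic theta lifting is thus a nonzero map from an irreducible representation, and hence an embedding. ∎

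## References

[Be] A. Beilinson, *Height pairing between algebraic cycles*, Lecture Notes in Math. 1289 (1987).

[BW] O. Bültel, T. Wedhorn, *Congruence relations for Shimura varieties associated to some unitary groups*, J. Inst. Math. Jussieu 5 (2006).

[Ch] Z. Chi, *Spherical representations of unitary groups at ramified places and the arithmetic inner product formula*, arXiv:2602.02492.

[CHLZ] S. Cho, Q. He, C.-h. Lee, Z. Zhang, *Arithmetic Siegel–Weil formulas for unitary Shimura varieties with Iwahori levels*, arXiv:2611.32570.

[GHN] U. Görtz, X. He, S. Nie, *Fully Hodge–Newton decomposable Shimura varieties*, Peking Math. J. 2 (2019).

[GI] W. T. Gan, A. Ichino, *The Gross–Prasad conjecture and local theta correspondence*, Invent. Math. 206 (2016).

[HKS] M. Harris, S. Kudla, W. Sweet, *Theta dichotomy for unitary groups*, J. Amer. Math. Soc. 9 (1996).

[Ho] B. Howard, *Linear invariance of intersections on unitary Rapoport–Zink spaces*, arXiv:1811.01482.

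[KM] S. Kudla, J. Millson, *Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables*, Publ. Math. IHÉS 71 (1990).

[KR] S. Kudla, M. Rapoport, *Special cycles on unitary Shimura varieties I, II*, Invent. Math. 184 (2011); J. reine angew. Math. 697 (2014).

[Liu1] Y. Liu, *Arithmetic theta lifting and L-derivatives for unitary groups I, II*, Algebra Number Theory 5 (2011).

[Liu2] Y. Liu, *Motivic generating functions and L-derivatives of cohomological automorphic representations*, arXiv:2611.10478.

[LL1] C. Li, Y. Liu, *Chow groups and L-derivatives of automorphic motives for unitary groups*, Ann. of Math. 194 (2021).

[LL2] C. Li, Y. Liu, *Chow groups and L-derivatives of automorphic motives for unitary groups, II*, Forum Math. Pi 10 (2022).

[Lu] Y. Luo, *Kudla–Rapoport conjecture for unramified maximal parahoric level*, arXiv:2504.18528.

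[LZ] C. Li, W. Zhang, *Kudla–Rapoport cycles and derivatives of local densities*, J. Amer. Math. Soc. 35 (2022).

[Mœ] C. Mœglin, *Classification et changement de base pour les séries discrètes des groupes unitaires p-adiques*, Pacific J. Math. 233 (2007).

[Mo] B. Moonen, *Serre–Tate theory for moduli spaces of PEL type*, Ann. Sci. ÉNS 37 (2004).

[MT] C. Mœglin, M. Tadić, *Construction of discrete series for classical p-adic groups*, J. Amer. Math. Soc. 15 (2002).

[Ra] M. Raum, *The geometric unitary Kudla conjecture*, arXiv:2603.04282.

[RSZ] M. Rapoport, B. Smithling, W. Zhang, *Arithmetic diagonal cycles on unitary Shimura varieties*, Compos. Math. 156 (2020).

[SZ] B. Sun, C.-B. Zhu, *Conservation relations for local theta correspondence*, J. Amer. Math. Soc. 28 (2015).

[Te] U. Terstiege, *On the regularity of special difference divisors*, arXiv:1209.1286.

[We] T. Wedhorn, *Ordinariness in good reductions of Shimura varieties of PEL-type*, Ann. Sci. ÉNS 32 (1999).

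[YZZ] X. Yuan, S. Zhang, W. Zhang, *The Gross–Zagier formula on Shimura curves*, Ann. of Math. Studies 184 (2013).

[Zh] B. Zhu, *Arithmetic Siegel–Weil formula on $\mathcal X_0(N)$*, arXiv:2304.10696.
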